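\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\QED}{\hfill{\bf Q.E.D.}\par\medskip}

\title{\Large\bf Volume entropy and the number of first integrals\\
of a geodesic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let the geodesic flow of a closed Riemannian $n$-manifold with infinite
fundamental group have $k\ge2$ independent first integrals, which are
either polynomial in the momenta with smooth coefficients, or real
analytic together with the metric. The integrals need not commute. It is
proved that $\Ric\ge-\kappa g$ implies the sharp bound
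$h^2\le\kappa\,(n-1-\lceil k/2\rceil)$ for the volume entropy $h$. In
particular, for $n\ge3$ a fundamental group of exponential growth allows
at most $2n-4$ independent integrals, and this number is attained. The
theorems of Kozlov and Kolokol'tsov on surfaces are thereby extended to
all dimensions without an involutivity assumption.
\\[4mm]
{\bf Running title:} Volume entropy and first integrals
\\[2mm]
{\bf MS Classification:} 37J30; 53D25; 53C22; 37D25
\end{abstract}

\section{Introduction}

A classical problem of Hamiltonian mechanics is to find out how many
conservation laws the topology of the configuration space allows. For
closed surfaces the answer is known. In 1979 V.~V.~Kozlov \cite{Koz}
proved that the geodesic flow of an analytic metric on a surface of genus
at least two has no analytic first integral independent of the energy.
V.~N.~Kolokol'tsov \cite{Kol} proved the same for smooth metrics and
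integrals polynomial in the momenta, that is, for Killing tensors. His
proof uses a holomorphic differential and is confined to dimension two.

In higher dimensions the main obstructions concern completely integrable
flows. I.~A.~Taimanov \cite{Tai} showed that $n$ independent commuting
analytic integrals on a closed $n$-manifold force the fundamental group
to be virtually abelian. Recently X.~Chen and X.~Jiang \cite{CJ} and
F.~Liu, X.~Liu and X.~Zhang \cite{LLZ} proved Paternain's conjecture that
such a flow has zero topological entropy. Both statements fail for smooth
integrals, by an example of A.~V.~Bolsinov and I.~A.~Taimanov \cite{BT}.
A.~V.~Bolsinov and B.~Jovanovi\'c \cite[Section 3.1]{BJ} asked for a
multidimensional analogue of Kolokol'tsov's theorem.

On a surface, one additional integral already means complete
integrability. In higher dimensions the integrals may be too few, or may
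fail to commute. Then there are no Liouville tori and the results above
do not apply. In this paper we treat an arbitrary family of integrals. We
determine the largest number of them which is compatible with exponential
growth of the fundamental group. More precisely, we find the largest
volume entropy which is compatible with a given number of integrals and a
given lower Ricci bound.

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension
$n\ge2$, and let $\Sigma$ be its unit cotangent bundle. We say that
$(M,g)$ {\em has $k$ independent integrals} if there are functions
$F_1,\dots,F_{k-1}$ on $\Sigma$, invariant under the geodesic flow, such
that $dF_1\wedge\dots\wedge dF_{k-1}$ is not identically zero and one of
the following conditions holds:
\par (P) each $F_i$ is the restriction of a homogeneous polynomial in the
momenta with smooth coefficients;
\par (A) $M$, $g$ and all $F_i$ are real analytic.
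\par\noindent
The energy is counted as the $k$-th integral. Homogeneity in (P) is no
restriction, because the homogeneous components of a polynomial integral
are integrals. Nothing is assumed about Poisson brackets or degrees.

The volume entropy is $h(g)=\lim_{r\to\infty}\frac1r\log\Vol B(x,r)$,
where $B(x,r)$ is a ball in the universal cover \cite{Man}. It is
positive iff $\pi_1(M)$ has exponential growth. If $\Ric\ge-\kappa g$,
Bishop's inequality gives $h(g)^2\le\kappa(n-1)$. Our results are the
following two theorems.

\begin{thm}\label{T1}
Let $(M,g)$ be a closed connected Riemannian $n$-manifold with infinite
fundamental group and with $\Ric\ge-\kappa g$, $\kappa\ge0$. If $(M,g)$
has $k\ge2$ independent integrals, then $k\le2n-2$ and
\begin{equation}\label{main}
h(g)^2\le\kappa\left(n-1-\left\lceil\frac k2\right\rceil\right).
\end{equation}
Conversely, for every $\kappa>0$ and $2\le k\le2n-2$, equality holds for
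some analytic metric with polynomial integrals.
\end{thm}

For $n=2$ this gives the theorems of Kozlov and Kolokol'tsov. In higher
dimensions it has consequences which do not involve the curvature.

\begin{thm}\label{T2}
Let $M$ be a closed connected manifold of dimension $n\ge3$.
\par I) If $\pi_1(M)$ has exponential growth, then every metric on $M$
has at most $2n-4$ independent integrals. The product of a closed
hyperbolic surface with the round $S^{n-2}$ has exactly $2n-4$.
\par II) If $n=3$ and some metric on $M$ has two independent integrals
besides the energy, then $M$ is finitely covered by $S^3$,
$S^2\times S^1$, $T^3$ or a Heisenberg nilmanifold.
\end{thm}

Theorem \ref{T1} is also an obstruction to a single additional integral.
Together with the entropy inequality of G.~Besson, G.~Courtois and
S.~Gallot \cite{BCG} it yields

\begin{cor}\label{C1}
Let $(M,g_0)$ be a closed manifold of constant curvature $-1$ and
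dimension $n\ge3$. Let $g$ be a smooth metric on $M$ with
$$\Ric\ge-(n-1)g,\qquad
\Vol(M,g)<\left(\frac{n-1}{n-2}\right)^{n/2}\Vol(M,g_0).$$
Then every polynomial integral of $g$ is a polynomial in the energy. If
$g$ is analytic, then every analytic integral on $\Sigma$ is constant.
\end{cor}

The proof of Theorem \ref{T1} takes place on the set of minimal
geodesics. We apply S.~L.~Ziglin's method of initial forms \cite{Zig} at
the typical points of an invariant measure on this set. Entropy forces
the initial forms to be constant in certain stable and unstable
directions. This is a relative of J.~Moser's argument that a horseshoe
excludes analytic integrals \cite{Mos}. We count these directions by the
formula of F.~Ledrappier and L.-S.~Young \cite{LY}, and we estimate the
exponents by the Riccati equation, as A.~Freire and R.~Ma\~n\'e do in
\cite{FM}. The absence of conjugate points then excludes one more
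integral, which makes the result sharp.
\\[2mm]
{\bf Remarks}.
{\bf 1.} Condition (P) or (A) cannot be replaced by smoothness. The
example in \cite{BT} has $n=3$, a fundamental group of exponential growth
and two independent smooth integrals besides the energy.
\par
{\bf 2.} For $n\ge4$ we have $2n-4\ge n$. Thus $n$ independent integrals,
with no condition on their brackets, exclude exponential growth exactly
when $n\le3$.
\par
{\bf 3.} Theorem \ref{T2} also holds for natural Hamiltonians
$\frac12|p|^2+V(x)$ and integrals on a single energy level $E>\max V$. In
the case (A) the potential is assumed to be analytic.
\par
{\bf 4.} The standard metrics on $S^3$, $S^2\times S^1$ and $T^3$ satisfy
the hypothesis of Theorem \ref{T2} II). We do not decide whether a
Heisenberg nilmanifold can occur. For commuting analytic integrals it is
excluded by \cite{Tai}.

\section{Preliminaries}

Let $\varphi_t$ be the geodesic flow on $\Sigma$, $X$ its generator and
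$\alpha$ the canonical contact form. The splitting $T\Sigma=\R X\oplus N$,
$N=\ker\alpha$, and the symplectic form $\omega=d\alpha|_N$ are invariant.
A vector $w\in N_z$ corresponds to a normal Jacobi field $J$ along the
geodesic of $z$, and $D\varphi_tw$ corresponds to $(J(t),J'(t))$. In a
parallel frame we have $J''+RJ=0$, where $R(t)$ is symmetric and $\tr R$
is the Ricci curvature in the direction of the geodesic. Up to sign,
\begin{equation}\label{wr}
\omega(w_1,w_2)=\langle J_1,J_2'\rangle-\langle J_1',J_2\rangle .
\end{equation}

Let $\mathcal M\subset\Sigma$ be the set of covectors whose geodesics
lift to globally minimizing lines in the universal cover. It is compact
and invariant, and it is nonempty when $\pi_1(M)$ is infinite. Its
geodesics have no conjugate points. By \cite[Theorem 9.6.7]{KH} (see also
\cite[Theorem 3.1]{KOS}), the topological entropy of
$\varphi_1|_{\mathcal M}$ is at least $h(g)$. The variational principle
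gives
\begin{equation}\label{vp}
h(g)\le\sup_\mu h_\mu ,
\end{equation}
where $\mu$ runs over the ergodic $\varphi_1$-invariant probability
measures on $\mathcal M$ and $h_\mu$ is the entropy of $\varphi_1$.

We regard such a $\mu$ as an ergodic measure of the diffeomorphism
$\varphi_1$ of $\Sigma$. Let $\lambda_1,\dots,\lambda_r$ be its distinct
positive Lyapunov exponents, with multiplicities $n_1,\dots,n_r$. The
unstable and stable Oseledets spaces $E^u_z$, $E^s_z$ lie in $N_z$,
because $\alpha$ is invariant. Since $\omega$ is invariant, the negative
exponents are the $-\lambda_i$, with the same multiplicities.

We use the theorem of Ledrappier and Young \cite[Section 7]{LY}, which
holds for every ergodic measure of a $C^2$ diffeomorphism of a closed
manifold. Let $\mu_z$ be the conditional measures of $\mu$ for a
measurable partition subordinate to the unstable manifolds. Then the
$\mu_z$ have almost everywhere a constant pointwise dimension $\delta$,
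and there are numbers $\gamma_i$ such that
\begin{equation}\label{ly}
h_\mu=\sum_i\gamma_i\lambda_i,\qquad \delta=\sum_i\gamma_i,\qquad
0\le\gamma_i\le n_i .
\end{equation}
If there are no positive exponents, then $h_\mu=0$.

For a smooth function or form $G$, we denote by $\ord_zG$ its order of
vanishing at $z$. We call $G$ {\em flat} at $z$ if $\ord_zG=\infty$. If a
function has finite order $d$ at $z$, then its Taylor term of degree $d$
is a well defined homogeneous polynomial on $T_z\Sigma$, called its
{\em initial form}.

\section{Proof of Theorem \ref{T1}}

We set $m=k-1\ge1$, $F=(F_1,\dots,F_m)$ and
$\Omega=dF_1\wedge\dots\wedge dF_m$. Conditions (P) and (A) enter only
through the first lemma.

\begin{lem}\label{flat}
The form $\Omega$ is not flat at any point of $\Sigma$.
\end{lem}
{\it Proof of the Lemma}. In the case (A) this follows from the
connectedness of $\Sigma$. In the case (P), let $K_i$ be the homogeneous
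polynomial which restricts to $F_i$, and let $H=\frac12|p|^2$. Outside the
zero section we write $T^*M=(0,\infty)\times\Sigma$, with $\rho=|p|$. Then
$$\widetilde\Omega:=dH\wedge dK_1\wedge\dots\wedge dK_m
=\rho^{a}\,d\rho\wedge\Omega$$
for some integer $a$. Hence $\Omega$ and $\widetilde\Omega$ are flat at
the same points of $\Sigma$. Let $Z\subset\Sigma$ be the set of these
points. It is invariant, since $\varphi_t^*\Omega=\Omega$.

In canonical coordinates each coefficient $c(x,p)$ of $\widetilde\Omega$
is a polynomial in $p$. Suppose that $c$ is flat at $(x_0,p_0)$. For every
multi-index $\beta$, the polynomial $\partial_x^\beta c(x_0,\cdot)$
vanishes with all its derivatives at $p_0$, so it is zero. Thus $c$ is
flat at every point over $x_0$. Consequently $Z$ is a union of fibres of
$\Sigma\to M$. Any two points of $M$ are joined by a geodesic, so $Z$ is
empty or equal to $\Sigma$. The latter is impossible because
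$\Omega\not\equiv0$. \QED

The next statement is Ziglin's lemma \cite{Zig}. We include the proof,
since our functions are only smooth.

\begin{lem}\label{zig}
For every $z\in\Sigma$ there are real polynomials $P_1,\dots,P_m$ such
that the functions $G_i=P_i(F)$ have finite orders $d_i\ge1$ at $z$ and
algebraically independent initial forms at $z$.
\end{lem}
{\it Proof of the Lemma}. Consider all $m$-tuples $G$ of polynomials in
$F$ which vanish at $z$ and for which $dG_1\wedge\dots\wedge dG_m$ is not
flat at $z$. By Lemma \ref{flat}, $F-F(z)$ is such a tuple. For each of
them the orders $d_i=\ord_zG_i$ are finite, and
$$\Delta(G)=\ord_z(dG_1\wedge\dots\wedge dG_m)-\sum_i(d_i-1)$$
is a nonnegative integer. We choose $G$ with $\Delta(G)$ minimal.

Suppose that the initial forms $f=(f_1,\dots,f_m)$ are algebraically
dependent. Give the variable $y_i$ the weight $d_i$, and take a nonzero
weighted homogeneous polynomial $Q(y)$ with $Q(f)=0$, of least weighted
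degree $D$. We may assume that $Q_m=\partial Q/\partial y_m$ is nonzero.
Then $Q_m(f)\ne0$ by the choice of $D$, and so
$$\ord_zQ_m(G)=D-d_m,\qquad \ord_zQ(G)>D .$$
Replace $G_m$ by $Q(G)$. The wedge product is multiplied by $Q_m(G)$, so
its order increases by exactly $D-d_m$. The sum of the $d_i$ increases by
more than $D-d_m$. This contradicts the minimality of $\Delta(G)$. \QED

From now on we fix an ergodic $\varphi_1$-invariant probability measure
$\mu$ on $\mathcal M$. One choice of the $P_i$ serves almost all points.

\begin{lem}\label{erg}
There are an invariant Borel set $\Lambda\subset\mathcal M$ with
$\mu(\Lambda)=1$, smooth integrals $G_1,\dots,G_m$ on $\Sigma$ and
integers $d_i\ge1$ with the following property. At every $z\in\Lambda$ we
have $\ord_zG_i=d_i$, and the initial forms $f^z_1,\dots,f^z_m$ are
algebraically independent.
\end{lem}
{\it Proof of the Lemma}. For a polynomial $P$ in $m$ variables put
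$v_z(P)=\ord_zP(F)$. We have $v_{\varphi_tz}=v_z$. For integers
$a,b\ge0$ consider
$$V_{a,b}(z)=\{P:\ \deg P\le a,\ v_z(P)\ge b\}.$$
In a chart this is the kernel of a linear map, depending continuously on
$z$, on a fixed finite-dimensional space. Hence $V_{a,b}$ is an invariant
Borel map into a finite union of Grassmannians. By ergodicity it is
constant almost everywhere. There are countably many pairs $(a,b)$.
Therefore $v_z$ is one and the same function for all $z$ in an invariant
Borel set $\Lambda\subset\mathcal M$ of full measure.

Apply Lemma \ref{zig} at one point of $\Lambda$. The orders $d_i$ are
then the same at all points of $\Lambda$. The initial forms at $z$ are
algebraically independent iff $\ord_zQ(G)$ equals the weighted degree of
$Q$ for every nonzero weighted homogeneous $Q$. This property depends
only on $v_z$. \QED

Let $z\in\Lambda$ and $f^z=(f^z_1,\dots,f^z_m)$. The lowest terms of the
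identities $G_i\circ\varphi_t=G_i$ and $XG_i=0$ give
\begin{equation}\label{inv}
f^{\varphi_tz}\circ D\varphi_t=f^z,\qquad \partial_{X(z)}f^z=0 .
\end{equation}
So we may regard the $f^z_i$ as algebraically independent polynomials on
$N_z$. We define
$$W_z=\{w\in N_z:\ \partial_wf^z\equiv0\}.$$
(In resolution of singularities such a space is called a directrix.) The
$f_i^z$ descend to algebraically independent polynomials on $N_z/W_z$.
Hence
\begin{equation}\label{count}
m\le2n-2-\dim W_z .
\end{equation}

To use this inequality we need two facts about Jacobi fields. The first
goes back to L.~W.~Green \cite{Gr} and P.~Eberlein \cite{Eb}. For the
version with a lower limit see also M.-C.~Arnaud \cite{Ar}.

\begin{lem}\label{green}
Along the geodesic of any $z\in\mathcal M$ there is a bounded symmetric
solution $U(t)$, $t\in\R$, of
\begin{equation}\label{ric}
U'+U^2+R=0
\end{equation}
such that every normal Jacobi field with
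$\liminf_{t\to+\infty}|J(t)|<\infty$ satisfies $J'=UJ$. In particular,
any two such fields are $\omega$-orthogonal.
\end{lem}
{\it Proof of the Lemma}. There are no conjugate points. So for $s\ne t$
there is a symmetric matrix $U_s(t)$ such that $Y'(t)=U_s(t)Y(t)$ for all
normal Jacobi fields $Y$ with $Y(s)=0$. As a function of $t$ it solves
(\ref{ric}). Let $A$ and $C$ be the matrix solutions of the Jacobi
equation with $A(0)=C'(0)=0$ and $A'(0)=C(0)=I$. Then
$U_s(0)=-A(s)^{-1}C(s)$. The constancy of the Wronskians gives
\begin{equation}\label{mon}
\frac{d}{ds}U_s(0)=A(s)^{-1}\bigl(A(s)^{-1}\bigr)^T .
\end{equation}
The origin of time is arbitrary, so $U_s(t)$ increases with $s$ on each
side of $t$. The index form is nonnegative on broken Jacobi fields which
vanish at both ends. This gives $U_s(t)\le U_{s'}(t)$ for $s'<t<s$.
Therefore
$$U_{t+1}(t)\le U_s(t)\le U_{t-1}(t)\qquad\text{for }|s-t|\ge1 .$$
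The outer matrices depend continuously on the point $\varphi_tz$ of the
compact set $\mathcal M$. Hence $U_s(t)$ is uniformly bounded for
$|s-t|\ge1$. The monotone limit $U=\lim_{s\to+\infty}U_s$ is a bounded
symmetric solution of (\ref{ric}).

By (\ref{mon}), $\int_1^\infty|A^{-1}|^2dt<\infty$. Moreover
$(A^{-1})'=-A^{-1}U_0$, so $\log|A^{-1}|$ is Lipschitz on $[1,\infty)$.
It follows that $A(t)^{-1}\to0$ as $t\to+\infty$. Now let $J(t_\nu)$ be
bounded for a sequence $t_\nu\to+\infty$. The Jacobi fields
$$Y_\nu(t)=J(t)-A(t)A(t_\nu)^{-1}J(t_\nu)$$
converge to $J$ and vanish at $t_\nu$. Passing to the limit in
$Y_\nu'=U_{t_\nu}Y_\nu$, we get $J'=UJ$. The last assertion follows from
(\ref{wr}) and the symmetry of $U$. \QED

\begin{lem}\label{exp}
The positive exponents of $\mu$ satisfy $\sum_in_i\lambda_i^2\le\kappa$.
\end{lem}
{\it Proof of the Lemma}. Let $z\in\mathcal M$ be a regular point in the
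sense of Oseledets. Choose a basis $J_1,\dots,J_q$ of $E^s_z$ adapted to
the Oseledets splitting, with exponents $\chi_1,\dots,\chi_q<0$. By Lemma
\ref{green}, $J_a'=UJ_a$. Since $U$ is bounded, the projection
$(J,J')\mapsto J$ is uniformly bi-Lipschitz on the graph of $U$. By
regularity, as the integer $T$ tends to infinity,
$$\frac1T\log|J_1(T)\wedge\dots\wedge J_a(T)|\to\chi_1+\dots+\chi_a .$$
Let $e_1(t),\dots,e_q(t)$ be obtained from $J_1(t),\dots,J_q(t)$ by the
Gram--Schmidt process. The derivative of $\log|J_1\wedge\dots\wedge J_a|$
is $\sum_{b\le a}\langle Ue_b,e_b\rangle$. Hence
$$\chi_a=\lim_{T\to\infty}\frac1T\int_0^T\langle Ue_a,e_a\rangle\,dt .$$
The Cauchy--Schwarz inequality and the trace of (\ref{ric}) give
$$\sum_a\chi_a^2\le\limsup_{T\to\infty}\frac1T\int_0^T\tr U^2\,dt
=\limsup_{T\to\infty}\frac1T\int_0^T(-\tr R)\,dt\le\kappa .$$
The left side equals $\sum_in_i\lambda_i^2$. \QED

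We now show that entropy makes $W_z$ large. At a regular point
$z\in\Lambda$ we set
$$j(z)=\min\{\dim(W_z\cap E^u_z),\ \dim(W_z\cap E^s_z)\}.$$

\begin{pr}\label{P1}
For $\mu$-almost every $z$ we have $h_\mu^2\le\kappa\,j(z)$.
\end{pr}
{\it Proof of Proposition \ref{P1}}. We may assume $h_\mu>0$. From
(\ref{ly}) and Lemma \ref{exp} we obtain
\begin{equation}\label{cs}
h_\mu^2\le\Bigl(\sum_i\gamma_i\Bigr)\Bigl(\sum_i\gamma_i\lambda_i^2\Bigr)
\le\kappa\,\delta .
\end{equation}
For almost every $z\in\Lambda$, the measure $\mu_z$ is carried by
$\Lambda$, has pointwise dimension $\delta$ at $\mu_z$-almost every
point, and gives positive mass to every neighborhood of $z$ in the
unstable manifold. Fix such a point and a chart of $\Sigma$ around it.

Let $\Psi$ be the map whose components are all partial derivatives
$\partial^\beta G_i$ with $|\beta|=d_i-1$, $i=1,\dots,m$. By Lemma
\ref{erg}, $\Psi$ vanishes at every point of $\Lambda$ in the chart. A
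vector $w$ lies in $\ker d\Psi(z)$ iff all derivatives of order $d_i-1$
of $\partial_wf_i^z$ vanish for every $i$. Since $\partial_wf^z_i$ is
homogeneous of degree $d_i-1$, this means $\partial_wf^z\equiv0$. Thus
$$\ker d\Psi(z)=\R X(z)\oplus W_z .$$
The unstable manifold of $z$ is an immersed $C^1$ manifold tangent to
$E^u_z\subset N_z$. The restriction of $\Psi$ to it has at $z$ a
differential with kernel $W_z\cap E^u_z$. By the implicit function
theorem, the zeros of this restriction near $z$ lie in a $C^1$
submanifold of dimension $\dim(W_z\cap E^u_z)$. This submanifold has
positive $\mu_z$-measure, so its Hausdorff dimension is at least
$\delta$. Together with (\ref{cs}) this gives
$$h_\mu^2\le\kappa\dim(W_z\cap E^u_z).$$
The map $\varphi_{-1}$ has the same entropy and the same positive
exponents. The same argument, applied to it, gives the inequality for
$E^s_z$. \QED

It follows from (\ref{count}) that $m\le2n-2-2j(z)$. The main point is
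that equality is impossible on a minimal geodesic.

\begin{pr}\label{P2}
For $\mu$-almost every $z$ we have $m\le2n-3-2j(z)$.
\end{pr}
{\it Proof of Proposition \ref{P2}}. Let $z\in\Lambda$ be regular and
recurrent. We write $W=W_z$, $f=f^z$, $j=j(z)$ and suppose that
$m=2n-2-2j$. Then (\ref{count}) gives $\dim W\le2j$, and therefore
\begin{equation}\label{eq}
W=(W\cap E^u_z)\oplus(W\cap E^s_z),\qquad \dim N_z/W=m .
\end{equation}
The symplectic group $Sp(N_z)$ acts on $m$-tuples of homogeneous
polynomials of degrees $d_1,\dots,d_m$ by $S\cdot f=f\circ S^{-1}$. Let
$\Gamma$ be the stabilizer of $f$. It preserves $W$ and its
$\omega$-orthogonal complement $W^\perp$, which has dimension $m$.

{\bf Step 1.} {\em The group $\Gamma$ acts on $W^\perp$ through a finite
group.}

By (\ref{eq}), $f$ induces a polynomial map $\bar f:N_z/W\to\R^m$ between
spaces of the same dimension. Its components are algebraically
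independent, so its Jacobian is not identically zero. Choose a basis
$v_1,\dots,v_m$ of $N_z/W$ consisting of points where the Jacobian does
not vanish. Every element of $\Gamma$ maps $v_a$ to a nondegenerate
solution $v$ of $\bar f(v)=\bar f(v_a)$. These solutions are isolated
points of an algebraic set, so there are finitely many of them. Hence the
image of $\Gamma$ in $GL(N_z/W)$ is finite. The form $\omega$ identifies
$W^\perp$ equivariantly with the dual of $N_z/W$, and the claim follows.

{\bf Step 2.} {\em There are integers $t_\nu\to+\infty$ such that, for
every nonzero $w\in W^\perp$, the sequence $|D\varphi_{t_\nu}w|$ is
bounded and bounded away from zero.}

Choose integers $t_\nu\to+\infty$ with $z_\nu=\varphi_{t_\nu}z\to z$. A
symplectic trivialization of $N$ near $z$ identifies $N_{z_\nu}$ with
$N_z$ and turns $D\varphi_{t_\nu}|_{N_z}$ into an element
$A_\nu\in Sp(N_z)$. By (\ref{inv}) we have $A_\nu\cdot f=f^{z_\nu}$. All
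$z_\nu$ belong to $\Lambda$, so $f_i^{z_\nu}$ is the Taylor term of $G_i$
of the fixed degree $d_i$. Therefore $A_\nu\cdot f\to f$.

The orbit $Sp(N_z)\cdot f$ is semialgebraic, so it contains a nonempty
open subset of its closure. By homogeneity it is open in its closure,
hence locally compact. By the open mapping theorem for transitive
actions, the natural map from $Sp(N_z)/\Gamma$ onto the orbit is a
homeomorphism. Consequently
$$A_\nu=B_\nu S_\nu,\qquad S_\nu\in\Gamma,\qquad B_\nu\to I .$$
By Step 1, $S_\nu w$ runs through a finite set of nonzero vectors. This
proves the claim.

{\bf Step 3.} By Step 2 and Lemma \ref{green}, any two vectors of
$W^\perp$ are $\omega$-orthogonal. Hence
$W^\perp\subset(W^\perp)^\perp=W$. Since $m\ge1$, there is a nonzero
$w\in W^\perp$. By (\ref{eq}) we can write $w=w^u+w^s$ with
$w^u\in E^u_z$ and $w^s\in E^s_z$. Then $|D\varphi_{t_\nu}w|$ tends to
infinity if $w^u\ne0$, and to zero if $w^u=0$. Both cases contradict
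Step 2. \QED

We can now prove the first part of the theorem. Since $\pi_1(M)$ is
infinite, $\mathcal M$ carries an ergodic measure $\mu$. Take a point $z$
at which both propositions hold. As $k=m+1$, Proposition \ref{P2} reads
$k\le2n-2-2j(z)$. Thus $k\le2n-2$, and the integer $j(z)$ is at most
$n-1-\lceil k/2\rceil$. Proposition \ref{P1} gives
$$h_\mu^2\le\kappa\left(n-1-\lceil k/2\rceil\right).$$
This holds for every ergodic $\mu$ on $\mathcal M$, so (\ref{main})
follows from (\ref{vp}).

Conversely, let $\kappa>0$ and $2\le k\le2n-2$. Put $q=\lceil k/2\rceil$
and $M=Y\times S^q$ with the product metric, where $S^q$ is round. Here
$Y$ is a circle if $q=n-1$. Otherwise $Y$ is a closed manifold of
dimension $n-q$ and constant curvature $-\kappa/(n-q-1)$. In both cases
$\pi_1(M)$ is infinite and
$$\Ric\ge-\kappa g,\qquad h(g)^2=\kappa(n-1-q).$$
The angular momentum $x\wedge p$ maps $T^*S^q$ onto the cone of
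decomposable bivectors of $\R^{q+1}$, which has dimension $2q-1$. So
$S^q$ has $2q-1$ independent linear integrals. Together with the energy
of $M$ they form $2q\ge k$ independent polynomial integrals. Equality
holds in (\ref{main}), and Theorem \ref{T1} is proved. \QED

\section{Proof of Theorem \ref{T2}}

I) Let $\pi_1(M)$ have exponential growth and let $g$ have $k\ge2$
independent integrals. By compactness, $\Ric\ge-\kappa g$ for some
$\kappa$. Since $h(g)>0$, inequality (\ref{main}) gives
$\lceil k/2\rceil\le n-2$, that is, $k\le2n-4$. The example at the end of
the previous section with $q=n-2$ attains this number.

II) For $n=k=3$, part I) shows that $\pi_1(M)$ does not have exponential
growth. We pass to an orientable cover and use the geometrization theorem
(see \cite[Chapter 1]{AFW}). The fundamental group of a nontrivial
connected sum contains a nonabelian free group, except for
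$\R P^3\#\R P^3$, which is covered by $S^2\times S^1$. A prime manifold
also has such a subgroup if it has a hyperbolic piece, or a Seifert piece
over a hyperbolic orbifold. Lattices in $Sol$ have exponential growth.
There remain the closed manifolds modelled on $S^3$, $S^2\times\R$,
$\R^3$ and $Nil$. They are finitely covered by the four manifolds in the
statement. \QED

To prove Corollary \ref{C1}, suppose that $g$ has a polynomial or
analytic integral which is not constant on $\Sigma$. Theorem \ref{T1}
with $k=2$ and $\kappa=n-1$ gives $h(g)^2\le(n-1)(n-2)$. By \cite{BCG},
every metric $g$ on $M$ satisfies
$$h(g)^n\Vol(M,g)\ge(n-1)^n\Vol(M,g_0).$$
These two inequalities contradict the assumption on the volume. Finally,
a homogeneous polynomial which is constant on $\Sigma$ is zero if its
degree is odd, and is a constant multiple of a power of the energy if its
degree is even.

For Remark 3 we use the Maupertuis principle. The level $E$ is the unit
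cotangent bundle of the Jacobi metric $g_E=2(E-V)g$, and the trajectories
on it are reparametrized geodesics of $g_E$. This settles the analytic
case. If an integral on the level is polynomial in the momenta, then its
even and odd parts are integrals, by the reversibility $p\mapsto-p$.
Multiplying their terms by powers of $|p|^2_{g_E}$ makes both parts
homogeneous and does not change them on the level. Among the functions
obtained in this way we can choose as many independent ones as were
given, and they satisfy (P) for $g_E$.

\end{document}
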